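\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}
\def\mP{\mathbb P}\def\mQ{\mathbb Q}\def\mH{\mathbb H}
\def\dif{\mathrm d}\def\eps{\varepsilon}\def\1{\mathbf 1}
\def\bu{\mathbf u}\def\bpsi{\boldsymbol\psi}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}
\allowdisplaybreaks

\begin{document}

\title[From rigid spheres to Vlasov--Navier--Stokes]{Derivation of the Vlasov--Navier--Stokes and Vlasov--Fokker--Planck--Navier--Stokes Systems from Randomly Forced Rigid Spheres}
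\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ rigid spheres, with radius and mass of order $1/N$, moving in a three-dimensional Navier--Stokes fluid with no-slip boundary conditions. The spheres have a thin repulsive coat and are driven by independent Brownian forces of intensity $\sigma_N$. If $\sigma_N\to\sigma>0$, we prove that the empirical measure and the fluid velocity approach the set of finite-energy weak solutions of the Vlasov--Fokker--Planck--Navier--Stokes system. If $\sigma_N\to0$ and $\sigma_N\log N\to\infty$, the limit is the Vlasov--Navier--Stokes system. The data may be large and the time interval is arbitrary. The proof uses the path-space entropy method, with the viscous dissipation bounding the cost of the change of measure.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and main contributions}
A thin spray is a cloud of small heavy particles carried by a viscous fluid. Its standard description is
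\begin{align}\label{VNS}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+\dv_v\big((u-v)f\big)=\sigma\Delta_vf,\\
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=\int_{\R^3}(v-u)f\,\dif v,\qquad \dv u=0,
\end{cases}
\end{align}
with $(x,v)\in\T^3\times\R^3$. This is the Vlasov--Navier--Stokes system if $\sigma=0$, and the Vlasov--Fokker--Planck--Navier--Stokes system if $\sigma>0$; see \cite{CP83,BDGM09,HMM20}. It is a long-standing problem to derive \eqref{VNS} from the motion of solid bodies in a fluid; see the discussions in \cite{DGR08,FLR21,HS23}.

We consider $N$ homogeneous balls $B_i=B(X_i,R)$ in $\T^3=\R^3/\mathbb Z^3$, with radius and mass
\[
R=\frac1{6\pi N},\qquad M=\frac1N+\frac43\pi R^3 .
\]
The fluid has unit density and viscosity. With $\Sigma=\nabla u+\nabla u^\top-p\,\mathrm{Id}$ and $n$ the outer normal of $B_i$, the equations are
\begin{align}\label{micro}
\begin{cases}
\partial_tu+u\cdot\nabla u=\dv\Sigma,\quad \dv u=0\quad\text{in }\T^3\setminus\bigcup_iB_i,\\
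u=V_i+\omega_i\times(x-X_i)\quad\text{on }\overline{B_i},\qquad \dot X_i=V_i,\\
M\,\dif V_i=\big(\int_{\partial B_i}\Sigma n\big)\dif t+\frac1N\big(F_i\,\dif t+\sqrt{2\sigma_N}\,\dif W_i\big),\\
\frac25MR^2\dot\omega_i=\int_{\partial B_i}(x-X_i)\times\Sigma n .
\end{cases}
\end{align}
The $W_i$ are independent Brownian motions. The force $F_i$ is a short-range repulsion that prevents contact, as is customary in simulations of suspensions \cite{GPHJ99}. We fix $2<a<b$, as close to $2$ as we like, and set
\[
F_i=-\nabla_{X_i}\Theta,\qquad \Theta(X)=\sum_{i<j}\theta\Big(\frac{|X_i-X_j|}R\Big),\qquad \theta(s)=\frac{(b-s)_+^3}{(s-a)^4}
\]
on $\mathcal O:=\{X:|X_i-X_j|>aR\text{ for all }i\ne j\}$.

The derivation given here has three new features.
\begin{enumerate}[(i)]
\item \emph{Fluid--solid coupling.} The fluid solves the time-dependent Navier--Stokes equations outside moving balls. Stokes' drag law is proved along the dynamics and is not part of the model.
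\item \emph{Large data and arbitrary times.} The particle inertia is of order one, the velocity distribution is not monokinetic, and the limit need not be smooth.
\item \emph{Vanishing noise.} The condition $\sigma_N\log N\to\infty$ allows $\sigma=0$. Neither the noise nor the coat then appears in the limit.
\end{enumerate}

When the particle configuration is prescribed, the right-hand side of the fluid equation in \eqref{VNS} is the Brinkman force of homogenization theory \cite{All91,DGR08,Hil18,CH20}. Those results need separation or statistical hypotheses on the configuration, and the obstacle is to propagate such hypotheses in time. For moving particles in a steady Stokes flow, mean-field limits are known without inertia \cite{Hof18,Mec19}, with vanishing inertia \cite{HS23}, and for monokinetic data on a short time interval \cite{HMS25}. The closest result with noise is due to Flandoli, Leocata and Ricci \cite{FLR21}. They obtain the two-dimensional version of \eqref{VNS}, with $\sigma>0$, from point particles coupled to the fluid by a postulated, mollified drag. The recent mean-field limits for singular kinetic systems \cite{BJS25,DJ26,FW26,NN26} concern binary forces and do not cover \eqref{micro}. We know of no earlier derivation of \eqref{VNS} from moving no-slip bodies, for any value of $\sigma$.

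Our starting point is the strategy of Hao, Zhang and Zhao \cite{HZZ26} for kinetic particles with Kato-class kernels; see \cite{JW16,Lac18} for earlier entropy arguments. Since force and noise act on the same variable, Girsanov's theorem removes an interaction at a cost given by its squared $L^2$ norm along trajectories. Exponential estimates for singular empirical fields can then be proved for a reference system and carried back. This needs no continuity or structure of the force. We apply it to the hydrodynamic force, which is an implicit functional of the history of all particles.

\subsection{Main results}
Fix $T>0$. The following hypothesis is in force everywhere below.

\begin{assumption}\label{ass}
The field $u_0\in L^2(\T^3)$ is divergence free, and $f_0$ is a probability density with $f_0(x,v)\le C(1+|v|)^{-6}$. The law of $(X_i^0,V_i^0)_{i\le N}$ is $f_0^{\otimes N}$ conditioned on $\min_{i\ne j}|X_i^0-X_j^0|>bR$. Finally,
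\[
\sigma_N\to\sigma\in[0,\infty),\qquad \sigma_N\log N\to\infty .
\]
\end{assumption}

The conditioning event has probability $1-O(N^2R^3)=1-O(1/N)$.

Let $\mH$ be the space of triples $\bu=(u,(V_i),(\omega_i))$, with $u\in L^2(\T^3)$ divergence free. For $\bpsi=(\psi,(\psi_i),(\psi_i'))\in\mH$, put
\[
\<\bu,\bpsi\>_\mH=\int_{\T^3}u\cdot\psi+\frac1N\sum_i\Big(V_i\cdot\psi_i+\frac25R^2\omega_i\cdot\psi_i'\Big).
\]
For $X\in\mathcal O$, let $\mathbb V(X)$ consist of the triples with $u\in H^1(\T^3)$ and $u=V_i+\omega_i\times(x-X_i)$ on each $B_i$. A \emph{test field} is a map $X\mapsto\bpsi(X)\in\mathbb V(X)$ on $\mathcal O$ which is $C^1$ into $\mH$ and whose first component is continuous into $H^1$.

\begin{definition}\label{def:micro}
A weak solution of \eqref{micro} consists of a stochastic basis carrying the $W_i$ and the $\mathcal F_0$-measurable data, and of a progressively measurable process $\bu$ with paths in $L^\infty(0,T;\mH)$, with the following properties. We set $\bu(0):=(u_0,V^0,0)$.
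\begin{enumerate}[(i)]
\item The path $X=X^0+\int_0^\cdot V$ stays in $\mathcal O$, and $\bu(t)\in\mathbb V(X(t))$ for a.e.\ $t$.
\item For each test field, evaluated along $X$, almost surely and for a.e.\ $t$,
\begin{align}\label{weak}
\begin{split}
\<\bu,\bpsi\>_\mH\Big|_0^t={}&\int_0^t\Big[\<\bu,\dot\bpsi\>_\mH+\int_{\T^3}(u\otimes u-\nabla u):\nabla\psi\Big]\dif s\\
&+\frac1N\sum_i\int_0^t\psi_i\cdot\big(F_i\,\dif s+\sqrt{2\sigma_N}\,\dif W_i\big).
\end{split}
\end{align}
\item Almost surely, for a.e.\ $t$,
\begin{align}\label{energy}
\frac12\|\bu(t)\|_\mH^2+\frac{\Theta(X(t))}N+\int_0^t\|\nabla u\|_2^2\,\dif s\le Z_t,
\end{align}
where $Z_t:=\frac12\|\bu(0)\|^2_\mH+3\sigma_Nt+\frac{\sqrt{2\sigma_N}}N\sum_i\int_0^tV_i\cdot\dif W_i$.
\end{enumerate}
\end{definition}

This is the usual formulation for rigid bodies in a viscous fluid \cite{Fei03}, with the random force added.

\begin{theorem}\label{thm:exist}
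Under Assumption \ref{ass}, system \eqref{micro} has a weak solution for every sufficiently large $N$.
\end{theorem}

\begin{definition}\label{def:macro}
Let $\mathcal S$ be the set of pairs $(f,u)$ with the following properties. The function $f$ is bounded, and $t\mapsto f_t$ is a $\mathcal W_1$-continuous curve of probability densities. The field $u\in L^2(0,T;H^1)$ is weakly continuous in $L^2$. The pair solves \eqref{VNS} in distributions with data $(f_0,u_0)$, and for a.e.\ $t$,
\begin{align}\label{energy-limit}
\mathcal E(t)+\int_0^t\Big(\|\nabla u\|_2^2+\iint|u-v|^2f\Big)\dif s\le\mathcal E(0)+3\sigma t,
\end{align}
where $\mathcal E(t):=\frac12\|u(t)\|_2^2+\frac12\iint|v|^2f_t$.
\end{definition}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, take for each $N$ any weak solution of \eqref{micro}. Let $u^N$ be its velocity field and $\mu^N_t=\frac1N\sum_i\delta_{(X_i(t),V_i(t))}$. Then
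\begin{align}\label{main}
\inf_{(f,u)\in\mathcal S}\Big[\esssup_{t\le T}\mathcal W_1(\mu_t^N,f_t)+\|u^N-u\|_{L^2((0,T)\times\T^3)}\Big]\longrightarrow0
\end{align}
in probability as $N\to\infty$.
\end{theorem}

Whenever $\mathcal S$ has a single element, the whole sequence converges to it. For exchangeable solutions this is propagation of chaos.

The proof uses two changes of measure. Up to inertial corrections, the hydrodynamic accelerations $G_i$ satisfy
\[
\sum_i\int_0^T|G_i|^2\dif t\le CN\int_0^T\|\nabla u\|_2^2\,\dif t\le CN .
\]
So the fluid can be removed at the cost $CN/\sigma_N$. Without the fluid, bringing $m$ particles into close encounters or dense clusters has probability at most $C^NN^{-cm}$. Hence only $O(N/(\sigma_N\log N))$ particles are ever in such a situation. The others obey Stokes' law with a polynomially small error. A second change of measure, of cost $o(N)$, compares them with independent particles in a given velocity field. This yields a density bound that is uniform as $\sigma_N\to0$.

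\begin{remark}\rm
Theorem \ref{thm:main} does not cover $\sigma_N\equiv0$ or spheres without a coat, and it gives no rate. It is stated for the set $\mathcal S$ because uniqueness is not available for general finite-energy solutions in three dimensions.
\end{remark}

\subsection{Structure and roadmap}
Section \ref{sec:pre} contains the tools. Section \ref{sec:exist} proves Theorem \ref{thm:exist} and derives separate momentum balances for the particles and the fluid. Section \ref{sec:entropy} carries out the two changes of measure. Section \ref{sec:limit} passes to the limit.

\subsection*{Notation and conventions}
\begin{itemize}
\item We always take $N$ large, and we use the two lengths
\[
r:=N^{-3/4},\qquad \eta:=N^{-1/30},\qquad R\ll r\ll\eta\ll1 .
\]
\item $\kappa$ is a smooth even probability density supported in the unit ball, and $\kappa_s=s^{-3}\kappa(\cdot/s)$.
\item A symbol without its particle index is a vector in $\R^{3N}$, with the Euclidean norm. $\mathcal W_1$ is the Wasserstein distance.
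\item Constants $C,c$ depend only on $T,a,b,f_0,u_0$ and $\sup_N\sigma_N$. The symbol $o_\mP(1)$ denotes a quantity tending to $0$ in probability.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Stokes correctors and a trace inequality}
Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and supported in $[0,\min(a/2,2))$. Let $h(s)=1$ for $s\le R$ and $h(s)=\frac{3R}{2s}-\frac{R^3}{2s^3}$ for $s\ge R$. For $\xi\in\R^3$ define
\[
\Phi(y)\xi=\curl\big(\tfrac12\chi(|y|/R)\,\xi\times y\big),\qquad
\Psi(y)\xi=\curl\big(\tfrac12\chi(8|y|/r)h(|y|)\,\xi\times y\big).
\]
Both fields are Lipschitz, divergence free, and equal to $\xi$ on $B(0,R)$. They are supported in $B(0,aR/2)$ and in $B:=B(0,r/4)$, respectively. We have
\[
|\Phi|+R|\nabla\Phi|\le C,\qquad |\Psi|\le CR/|y|,\qquad|\nabla\Psi|\le CR/|y|^2 .
\]
For $R<|y|<r/8$, the field $\Psi\xi$ is the Stokes flow around a ball translating with velocity $\xi$. Its pressure is $p=\frac{3R}2\xi\cdot y/|y|^3$, and its traction on the sphere is the constant $-\frac3{2R}\xi$. Such correctors are classical \cite{All91,DGR08}.

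\begin{lemma}\label{lem:stokes}
Let $u\in H^1(\T^3)$ be divergence free and equal to $V+\omega\times y$ on $B(0,R)$. Put $[u]=\kappa_{r/4}*u(0)$ and $D^2=|V|^2+N\|\nabla u\|_{L^2(B)}^2$. For $|\xi|=1$,
\begin{gather}
\Big|N\int\nabla u:\nabla(\Psi\xi)-\xi\cdot(V-[u])\Big|\le Cr^{-1/2}\|\nabla u\|_{L^2(B)}\le CN^{-1/8}D,\label{st1}\\
|V-[u]|^2\le(1+CN^{-1/8})\,N\|\nabla u\|^2_{L^2(B)},\label{st2}\\
N\int|u|\,|u-V|\,|\nabla\Psi|\le CrD^2,\qquad N\|\Psi\|_2\le CN^{-3/8}.\label{st3}
\end{gather}
\end{lemma}

\begin{proof}
Let $w=u-[u]$ and $\Sigma_0=\nabla(\Psi\xi)+\nabla(\Psi\xi)^\top-\chi(8|y|/r)\,p\,\mathrm{Id}$. Since $\dv w=0$,
\[
\int\nabla u:\nabla(\Psi\xi)=\int_{|y|>R}\Sigma_0:\nabla w=6\pi R\,\xi\cdot(V-[u])-\int_{|y|>R}w\cdot\dv\Sigma_0 .
\]
In the last integral, $\dv\Sigma_0$ vanishes outside $r/8\le|y|\le r/4$ and is bounded by $CRr^{-3}$. Poincar\'e's inequality and $6\pi RN=1$ give \eqref{st1}.

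Next apply \eqref{st1} to $u=\Psi\xi$, for which $V=\xi$, $|[u]|\le CR/r$ and $D\le C$. We get $N\|\nabla(\Psi\xi)\|_2^2\le1+CN^{-1/8}$. Then \eqref{st2} follows from \eqref{st1} and the Cauchy--Schwarz inequality.

Finally, the inequalities of Hardy and Poincar\'e give $\int_B|w|^2|y|^{-2}\le C\|\nabla u\|_{L^2(B)}^2$, and \eqref{st2} gives $|[u]|\le CD$. So the first quantity in \eqref{st3} is at most $C(N^{-1}+r)D^2$. The second is at most $CNRr^{1/2}$.
\end{proof}

The next lemma identifies the singular empirical field that we shall have to control.

\begin{lemma}\label{lem:trace}
Suppose that finitely many points $x_i\in\T^3$ satisfy, for every $i$,
\[
\frac1N\sum_{j\ne i}|x_i-x_j|^{-4/3}\1_{\{|x_i-x_j|\le\eta\}}\le1 .
\]
Then, for every $u\in H^1(\T^3)$,
\[
\frac1N\sum_i\big|\kappa_{r/4}*u(x_i)-\kappa_{\eta/2}*u(x_i)\big|^2\le C\eta^{1/3}\|\nabla u\|_2^2 .
\]
\end{lemma}

\begin{proof}
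We have $|\partial_s(\kappa_s*u)(x)|\le Cs^{-3}\int_{B(x,s)}|\nabla u|$. Hence the $i$-th difference is at most $C\int k_i|\nabla u|$, where $k_i(x)=(|x-x_i|\vee r)^{-2}\1_{\{|x-x_i|\le\eta/2\}}$. Moreover,
\[
\int k_ik_j\le C(|x_i-x_j|\vee r)^{-1}\1_{\{|x_i-x_j|\le\eta\}} .
\]
The row sums of this Gram matrix are at most $C(r^{-1}+N\eta^{1/3})\le CN\eta^{1/3}$. Its operator norm obeys the same bound, which proves the lemma.
\end{proof}

\subsection{Relative entropy and change of drift}
We use the following exponential form of the entropy transfer in \cite{HZZ26}.

\begin{lemma}\label{lem:gir}
Let $\Gamma$ be progressively measurable, with values in $\R^{3N}$ and $\int_0^T|\Gamma|^2\le K$ for a constant $K$. There is a probability $\mQ$, equal to $\mP$ on $\mathcal F_0$, under which $\widetilde W=W+(2\sigma_N)^{-1/2}\int_0^\cdot\Gamma$ is a Brownian motion independent of $\mathcal F_0$. The relative entropy of $\mP$ with respect to $\mQ$ is at most $K/(4\sigma_N)$, and for every event $A$,
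\begin{align}\label{transfer}
\mP(A)\le\exp\big(K/(4\sigma_N)\big)\,\mQ(A)^{1/2}.
\end{align}
\end{lemma}

\begin{proof}
Girsanov's theorem gives $\mQ$, with $\dif\mP/\dif\mQ=\exp(L_T-\frac12\<L\>_T)$ and $L=(2\sigma_N)^{-1/2}\int\Gamma\cdot\dif\widetilde W$. Here $\<L\>_T\le K/(2\sigma_N)$. The entropy equals $\frac12\E\<L\>_T$, and the second moment of the density under $\mQ$ is at most $\exp(K/(2\sigma_N))$. The Cauchy--Schwarz inequality gives \eqref{transfer}.
\end{proof}

\subsection{An abstract estimate for encounters}
This subsection involves no fluid. It supplies the exponential estimate for the reference system, in place of the subgaussian estimate of \cite{HZZ26}. The device of integrating over translations of dynamical clusters comes from the kinetic theory of gases; see \cite{BGSS22}.

Let $\varrho_{ij}=\varrho_{ji}\in(0,1/4)$ satisfy $\max_i\sum_{j\neq i}\varrho_{ij}^2\le\lambda$. Let $\mathsf F:\T^3\to\R^3$ be Lipschitz and vanish for $|y|\ge\min\varrho_{ij}$. Given deterministic c\`adl\`ag paths $w_i$, consider on $[0,T]$
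\begin{align}\label{ode}
\dot x_i=v_i,\qquad v_i(t)=w_i(t)+\int_0^t\sum_{j\ne i}\mathsf F(x_i-x_j)\,\dif s .
\end{align}
We say that $i$ \emph{has an encounter} if $|x_i(t)-x_j(t)|\le\varrho_{ij}$ for some $j\ne i$ and $t\le T$.

\begin{lemma}\label{lem:enc}
Let $C_0>0$ and let $m\ge1$ be an integer. Consider the initial positions $x(0)\in(\T^3)^N$ for which $\sup_t\sum_i|v_i(t)|\le C_0N$ and at least $2m$ particles have an encounter. Their Lebesgue measure is at most $(CN\lambda/m)^m$, where $C$ depends only on $C_0$ and $T$.
\end{lemma}

\begin{proof}
Keep the particles at rest for $t\in[-1,0)$. Let $T_{ij}$ be the first $t\in[-1,T]$ with $|x_i-x_j|\le\min(1,1+t)\varrho_{ij}$. Go through the pairs with finite $T_{ij}$ in increasing order, breaking ties by a fixed rule, and keep a pair if it closes no cycle with those already kept. This produces a forest with at least $m$ edges. Call its first edges $\pi_1,\dots,\pi_m$, and their times $t_1\le\dots\le t_m$.

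Fix such an ordered forest. For $\pi_l=\{i<j\}$ put $z_l=x_i(0)-x_j(0)$. As there is no cycle, $z_1,\dots,z_m$ are independent and uniform on $\T^3$ under Lebesgue measure.

Define the $l$-th auxiliary motion by deleting from \eqref{ode} the forces between different components of the graph with edges $\pi_1,\dots,\pi_{l-1}$. By translation invariance, its velocities depend on $x(0)$ only through $z_1,\dots,z_{l-1}$. Let $\mathsf s_l$ be the first time at which they violate $\sum_i|v_i|\le C_0N$, or $T$ if there is none. Let $\mathsf t_l=\mathsf t_l(z_1,\dots,z_l)$ be the time $T_{\pi_l}$ computed for this motion.

Suppose that $x(0)$ lies in the set under study and produces this forest. The deleted forces vanish along the true motion before $t_l$. By uniqueness the two motions agree up to $t_l$, so $t_l=\mathsf t_l\le\mathsf s_l$. The measure to be estimated is therefore at most
\begin{align}\label{forest}
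\sum_{\pi_1,\dots,\pi_m}\int\1\{\mathsf t_1\le\dots\le\mathsf t_m,\ \mathsf t_l\le\mathsf s_l\text{ for all }l\}\,\dif z_1\cdots\dif z_m .
\end{align}

Fix $\pi_k,z_k$ for $k<l$, and let $-1\le t<t'\le\mathsf s_l$. The values of $z_l$ with $\mathsf t_l\in(t,t']$ lie in the region newly swept during $(t,t']$ by a growing or moving ball of radius at most $\varrho_{ij}$. Its volume is at most $C\varrho_{ij}^2\int_t^{t'}(1+|v_i|+|v_j|)$, with the auxiliary velocities. The sum over $\pi_l$ is at most $CN\lambda(t'-t)$, and $\{\mathsf t_l=-1\}$ is a null set. Summing and integrating in the order $l=m,\dots,1$, we bound \eqref{forest} by $(CN\lambda(T+1))^m/m!$.
\end{proof}

\section{Proof of Theorem \ref{thm:exist} and momentum balances}\label{sec:exist}

\subsection{Proof of Theorem \ref{thm:exist}}
Here $N$ is fixed. We use a standard penalization of the rigidity constraint.

\emph{Step 1: approximation.} Let $\Pi_n$ be the orthogonal projection onto divergence-free trigonometric polynomials of degree at most $n$. Put $q_i(\bu,X)=\1_{B_i}(u-V_i-\omega_i\times(x-X_i))$ and solve
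\begin{gather*}
\partial_tu+\Pi_n(u\cdot\nabla u)=\Delta u-n\Pi_n\sum_iq_i,\qquad \tfrac25R^2\dot\omega_i=nN\int(x-X_i)\times q_i,\\
\dot X_i=V_i,\qquad\dif V_i=\Big(nN\int q_i+F_i\Big)\dif t+\sqrt{2\sigma_N}\,\dif W_i,
\end{gather*}
starting from $(\Pi_nu_0,V^0,0)$ and $X^0$. This is a finite-dimensional SDE with locally Lipschitz coefficients. It\^o's formula gives \eqref{energy}, with the extra term $n\sum_i\int_0^t\|q_i\|_2^2$ on the left. So the solution $(\bu^n,X^n)$ is global. By the Burkholder--Davis--Gundy inequality, the supremum $Q_n$ of this left-hand side has bounded expectation.

On $\{Q_n\le Q\}$, the path $X^n$ stays in a compact set $\mathcal K_Q\subset\mathcal O$. For any test field, \eqref{weak} holds up to the time integral of
\[
n\sum_i\int q_i\cdot(\psi-\Pi_n\psi)-\int u^n\otimes u^n:\nabla(\psi-\Pi_n\psi).
\]
On the same event, this error is at most a constant times $n^{-1/2}+\sup_{\mathcal K_Q}\|\psi-\Pi_n\psi\|_{H^1}$, which tends to zero.

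\emph{Step 2: compactness.} Choose countably many test fields $\bpsi^k$ whose values span a dense subspace of $\mathbb V(X)$ for every $X$. One can take the fields $\Phi(y)\xi$ and $\chi(|y|/R)\xi\times y$, with $y=x-X_i$, together with products $\gamma(X)\phi$. Here $\gamma$ is a smooth cutoff, and $\phi$ is smooth, divergence free, and zero near the balls whenever $X\in\operatorname{supp}\gamma$.

For every $Q$ and $\delta>0$ there is $l$ such that, for all $X\in\mathcal K_Q$ and $\mathbf w\in\mH$ with first component $w\in H^1$,
\begin{align}\label{ehr}
\|\mathbf w\|_\mH\le\delta\|\nabla w\|_2+l\sum_{k\le l}|\<\mathbf w,\bpsi^k(X)\>_\mH|+l\sum_i\|q_i(\mathbf w,X)\|_2 .
\end{align}
Otherwise Rellich's theorem would give some $X$ and a unit vector in $\mathbb V(X)$ orthogonal to all $\bpsi^k(X)$.

By Step 1, the processes $X^n$ and $\<\bu^n,\bpsi^k(X^n)\>_\mH$ are tight for uniform convergence. Also $\bu^n$ is tight for the weak topology of $L^2(0,T;H^1\times\R^{6N})$. By Jakubowski's version of Skorokhod's theorem \cite{Jak97}, we may assume that these variables, together with $Q_n$, the data and the Brownian motions, converge almost surely along a subsequence.

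Let $X$ be the limit of $X^n$. Since $H^1\subset L^6$, we have $q_i(\bu^n,X)\to0$ in $L^2_{t,x}$. Applying \eqref{ehr} to $\bu^n-\bu^{n'}$ at $X(t)$ shows that $\bu^n$ converges strongly in $L^2(0,T;\mH)$. By interpolation, $u^n$ converges in $L^2(0,T;L^4)$. The limit noise is a Brownian motion for the filtration generated by the limit variables. The stochastic integrals converge in probability, because the Brownian motions converge uniformly and the integrands converge in $L^2(0,T)$ \cite[Lemma 2.1]{DGT11}. We obtain \eqref{weak} in the limit, and \eqref{energy} by lower semicontinuity. \qed

\subsection{Momentum balances}
From now on we consider an arbitrary weak solution and write $u$ for $u^N$. Let
\[
\zeta:=T\wedge\inf\Big\{t:Z_t\ge\mathcal E(0)+3T\sup_N\sigma_N+1\Big\}.
\]
By \eqref{energy}, for a.e.\ $t<\zeta$,
\begin{align}\label{apriori}
\|u(t)\|_2^2+\frac1N|V(t)|^2+\frac1N\Theta(X(t))+\int_0^\zeta\|\nabla u\|_2^2\,\dif s\le C .
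\end{align}
The martingale part of $Z$, stopped at $\zeta$, thus has bracket at most $C/N$. With the law of large numbers for $Z_0$, this gives
\begin{align}\label{zeta}
\mP(\zeta=T)\to1,\qquad\sup_{t\le T}|Z_t-\mathcal E(0)-3\sigma t|=o_\mP(1).
\end{align}

The balls $B_i'=B(X_i,aR/2)$ are disjoint. Put $d_i^2=|V_i|^2+N\|\nabla u\|^2_{L^2(B_i')}$. The mean of $u$ on $B_i$ is $V_i$, so \eqref{apriori} and Poincar\'e's inequality give
\begin{align}\label{di}
\sum_i\int_0^\zeta d_i^2\,\dif t\le CN,\qquad\|u\|_{L^2(B_i')}+\|u-V_i\|_{L^2(B'_i)}\le CR^{3/2}d_i .
\end{align}
With $\Phi_i=\Phi(\cdot-X_i)$, define vectors $I_i,G_i,H_i$ by
\begin{gather*}
\xi\cdot I_i=N\int u\cdot\Phi_i\xi,\qquad \xi\cdot G_i=-N\int\nabla u:\nabla(\Phi_i\xi),\\
\xi\cdot H_i=N\int u\cdot\big((u-V_i)\cdot\nabla\big)\Phi_i\xi .
\end{gather*}

\begin{lemma}\label{lem:particle}
The process $P_i=V_i+I_i$ has a continuous version, with $|P_i(0)-V_i^0|\le CN^{-1/2}$ and
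\begin{align}\label{P}
\dif P_i=(G_i+H_i+F_i)\,\dif t+\sqrt{2\sigma_N}\,\dif W_i .
\end{align}
For a.e.\ $t<\zeta$,
\begin{align}\label{GHI}
|G_i|\le Cd_i,\quad|I_i|\le C\min(N^{-2}d_i,N^{-1/2}),\quad|H_i|\le C\min(N^{-1}d_i^2,N^{1/2}d_i).
\end{align}
\end{lemma}

\begin{proof}
Take $\psi=N\Phi_i\xi$ in \eqref{weak}. For \eqref{GHI}, use the bounds on $\Phi$, the Cauchy--Schwarz inequality and \eqref{di}. The second bounds on $I_i$ and $H_i$ use $\|u\|_{L^2(B_i')}\le C$.
\end{proof}

\begin{lemma}\label{lem:fluid}
For smooth divergence-free $\psi$ on $\T^3$ and a.e.\ $t<\zeta$,
\begin{align}\label{fluid}
\begin{split}
\int(u(t)-u_0)\cdot\psi={}&\int_0^t\Big[\int(u\otimes u-\nabla u):\nabla\psi-\frac1N\sum_iG_i\cdot\psi(X_i)\Big]\dif s\\
&+O(N^{-1}\|\psi\|_{C^1}).
\end{split}
\end{align}
In particular, for $s,t<\zeta$ outside a null set,
\begin{align}\label{time}
\Big|\int(u(t)-u(s))\cdot\psi\Big|\le C\|\psi\|_{C^1}\big(|t-s|^{1/2}+N^{-1}\big).
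\end{align}
\end{lemma}

\begin{proof}
Assume $\|\psi\|_{C^1}\le1$. With $y=x-X_i$, the field $A_i=\int_0^1s\,\psi(X_i+sy)\times y\,\dif s$ satisfies $\curl A_i=\psi$ near $X_i$. Put $c_i=\curl(\chi(|y|/R)A_i)$. Then $\psi-\sum_ic_i$ is a test field that vanishes on all the balls. Each $c_i$ is supported in $B_i'$, and
\[
|c_i|\le C,\qquad|\nabla c_i-\nabla\Phi_i\,\psi(X_i)|\le C,\qquad|\partial_tc_i|\le C|V_i|/R .
\]
By \eqref{di},
\[
\Big|\int\nabla u:\nabla c_i+\frac1NG_i\cdot\psi(X_i)\Big|+\Big|\int u\cdot(\partial_tc_i+u\cdot\nabla c_i)\Big|\le CR^2(d_i+d_i^2).
\]
After summation and integration in time, this is $O(1/N)$. Also $\|\sum_ic_i\|_2\le C/N$. So \eqref{weak} gives \eqref{fluid}. The bracket in \eqref{fluid} is bounded in $L^2(0,\zeta)$, which gives \eqref{time}.
\end{proof}

\section{Entropy estimates and the drag law}\label{sec:entropy}

\subsection{Uniform control of the singular empirical field}
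Define
\[
\delta_{ij}(t)=\min_{s\le t}|X_i(s)-X_j(s)|,\qquad S_i(t)=\frac1N\sum_{j\ne i}\delta_{ij}(t)^{-4/3}\1_{\{\delta_{ij}(t)\le\eta\}} .
\]
Each $S_i$ is adapted and nondecreasing. If $S_i(t)<1$, then $\delta_{ij}(t)>r$ for all $j\ne i$.

\begin{proposition}\label{prop:field}
We have
\[
\E\Big[\1_{\{\zeta=T\}}\,\#\{i:S_i(T)\ge1\}\Big]\le\frac{CN}{\sigma_N\log N}.
\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:gir} cannot be applied to \eqref{P} directly, because $H$ is too large in $L^2$ and $\dot X\ne P$. The first two steps remove these defects. Time norms are taken on $(0,\zeta)$, and
\[
\eps:=N^{-7/4},\qquad q:=N\eps=N^{-3/4}.
\]

\emph{Step 1: replacing $H$ by a few kicks.} By \eqref{di} and \eqref{GHI},
\[
\sum_i\|H_i\|_{L^1}\le C,\qquad\|H\|_{L^2}\le CN,\qquad\|I\|_{L^2}\le CN^{-3/2}\le C\eps N^{1/2}.
\]
Define an adapted process $e$ in $\R^{3N}$, with $e(0)=0$, as follows. Between the points of the grid $N^{-4}\mathbb N$ it solves $\dot e=H-e/\eps$. At each grid point, every coordinate is moved towards zero by the largest integer multiple of $q$ not exceeding its absolute value. Let $J$ accumulate the amounts removed, so that
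\[
\dif e=(H-e/\eps)\,\dif t-\dif J .
\]
On one grid interval, $\int|H|\le N^{-2}\|H\|_{L^2}\le q$. Hence every coordinate of $e$ is bounded by $2q$. For each coordinate $\alpha$, differentiating $|e_\alpha|$ gives
\[
\eps^{-1}\|e_\alpha\|_{L^1}+\int|\dif J_\alpha|\le\|H_\alpha\|_{L^1}.
\]
It follows that $\|e\|_{L^2}^2\le Cq\eps=C\eps^2N$. It also follows that $J$ consists of at most $C/q$ elementary kicks, each specified by a grid point, a coordinate and a sign. So on $\{\zeta=T\}$, the path $J$ belongs to a deterministic set $\mathcal J$ with
\[
|\mathcal J|\le(CN^5)^{C/q}\le2^N .
\]

\emph{Step 2: an exactly kinetic process.} Let $\dot y=-y/\eps+e-I$ with $y(0)=0$. By Young's convolution inequality,
\begin{align}\label{y}
\|y\|_{L^2}\le C\eps^2N^{1/2},\quad\|\dot y\|_{L^2}\le C\eps N^{1/2},\quad\|y\|_{L^\infty}\le C\eps^{3/2}N^{1/2}=CN^{-17/8}.
\end{align}
Set $\widetilde X=X-y$ and $\widetilde V=P-e+y/\eps$. Then $\dif\widetilde X=\widetilde V\dif t$, and $\sum_i|\widetilde V_i|\le C_0N$ on $[0,T]$ when $\zeta=T$.

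By \eqref{apriori}, $|X_i-X_j|/R\ge s_N:=a+cN^{-1/4}$ up to time $\zeta$. Replace $\theta'(s)$ by $\theta'(s_N)s/s_N$ for $0\le s\le s_N$. The resulting pair force $\mathsf F$ has range $bR$ and Lipschitz constant at most
\[
CR^{-2}(s_N-a)^{-6}\le CN^{7/2}=C\eps^{-2}.
\]
Let $\widetilde F_i=\sum_{j\ne i}\mathsf F(\widetilde X_i-\widetilde X_j)$. Only indices $j$ with $|X_i-X_j|\le(b+1)R$ contribute to $F_i-\widetilde F_i$. Their number is bounded, since the balls are disjoint. Hence $|F-\widetilde F|\le C\eps^{-2}|y|$. We arrive at
\begin{gather*}
\dif\widetilde V=(\widetilde F+\Gamma)\,\dif t+\dif J+\sqrt{2\sigma_N}\,\dif W,\\
\Gamma:=G+\frac{e+\dot y}\eps+F-\widetilde F,\qquad\int_0^\zeta|\Gamma|^2\dif t\le CN .
\end{gather*}
Set $\Gamma=0$ after $\zeta$, and let $\mQ,\widetilde W$ be given by Lemma \ref{lem:gir}. On $\{\zeta=T\}$, the pair $(\widetilde X,\widetilde V)$ solves \eqref{ode} from $X^0$, with
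\[
w=P(0)+J+\sqrt{2\sigma_N}\,\widetilde W .
\]

\emph{Step 3: counting encounters.} Fix deterministic symmetric radii such that
\begin{align}\label{radii}
r\le r_{ij}\le\eta,\qquad\max_i\sum_{j\ne i}r_{ij}^2\le9\eta^{2/3}.
\end{align}
Let $\mathcal N$ be the number of $i$ such that $\delta_{ij}(T)\le r_{ij}$ for some $j\ne i$. On $\{\zeta=T\}$, by \eqref{y}, each of them has an encounter for $\widetilde X$ with $\varrho_{ij}=2r_{ij}$.

The difference $P_i(0)-V_i^0$ is a bounded function of $X_i^0$. So $(X^0,P(0))$ has a density bounded by $C^N\prod_i(1+|p_i|)^{-6}$. Under $\mQ$ it is independent of $\widetilde W$. Apply Lemma \ref{lem:enc} for each value of $P(0)$ and $\widetilde W$ and each element of $\mathcal J$, then integrate and sum. This gives
\[
\mQ(\zeta=T,\ \mathcal N\ge2m)\le C^N\big(CN\eta^{2/3}/m\big)^m .
\]
Take $m=\lceil C_1N/(\sigma_N\log N)\rceil$ with $C_1\ge1$. The expression in parentheses is then at most $\eta^{1/2}=N^{-1/60}$. By \eqref{transfer}, for $C_1$ large enough,
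\begin{align}\label{count}
\mP(\zeta=T,\ \mathcal N\ge2m)\le\exp\Big(\frac{CN}{\sigma_N}-\frac{C_1N}{120\,\sigma_N}\Big)\le\exp(-N).
\end{align}

\emph{Step 4: random radii.} Now choose the $r_{ij}$, $i<j$, independently of each other and of the solution, with values in $[r,\eta]$ and
\[
\mP(r_{ij}\ge s)=N^{-1}s^{-4/3},\qquad r\le s\le\eta .
\]
Then $\sum_j\E r_{ij}^2\le Nr^2+3\eta^{2/3}\le4\eta^{2/3}$. Since $\exp(x)\le1+2x$ on $[0,1]$, we get $\E\exp(\eta^{-2}\sum_jr_{ij}^2)\le\exp(8\eta^{-4/3})$. So \eqref{radii} fails with probability at most $N\exp(-\eta^{-4/3})$. Together with \eqref{count}, this gives $\E[\1_{\{\zeta=T\}}\mathcal N]\le2m+1$.

Finally, condition on the solution. If $S_i(T)\ge1$, the independent events $\{r_{ij}\ge\delta_{ij}(T)\}$, $j\ne i$, have probabilities summing to at least $1$. One of them therefore occurs with probability at least $1/2$. Thus $\#\{i:S_i(T)\ge1\}$ is at most twice the conditional expectation of $\mathcal N$, and the proposition follows.
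\end{proof}

\subsection{Stokes' law along trajectories}
Put $D_i^2=|V_i|^2+N\|\nabla u\|^2_{L^2(B(X_i,r/4))}$ and
\[
\tau_i:=\zeta\wedge\inf\Big\{t:S_i(t)\ge1\ \text{ or }\int_0^tD_i^2\,\dif s\ge N^{1/4}\Big\}.
\]
We call $i$ \emph{active} at times $t<\tau_i$. For active $i$, we have $F_i=0$ and the balls $B(X_i,r/4)$ are disjoint. Hence
\begin{align}\label{Di}
\sum_i\int_0^{\tau_i}D_i^2\,\dif t\le CN .
\end{align}
So at most $CN^{3/4}$ particles are stopped by the integral condition. By \eqref{zeta}, Proposition \ref{prop:field} and $\sigma_N\log N\to\infty$,
\begin{align}\label{few}
\frac1N\#\{i:\tau_i<T\}=o_\mP(1).
\end{align}
Let
\[
\bar u=\kappa_{\eta/2}*u,\qquad[u]_i=\kappa_{r/4}*u(X_i),\qquad g_i=\1_{\{t<\tau_i\}}\big(\bar u(X_i)-V_i\big).
\]
We set $\bar u=0$ for $t\ge\zeta$ and on the null set where \eqref{apriori} fails. Then $\|\bar u(t)\|_{C^1}\le C\eta^{-5/2}$ for all $t$.

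\begin{proposition}\label{prop:drag}
There are progressively measurable processes $E_i$ such that
\begin{align}\label{Ei}
\frac1N\sum_i\int_0^{\tau_i}\big(|E_i|^2+|[u]_i-\bar u(X_i)|^2\big)\dif t\le C\eta^{1/3},\qquad\frac1N\sum_i\int_0^T|g_i|^2\dif t\le C,
\end{align}
and, for a.e.\ $t<\tau_i$,
\begin{gather}
V_i(t)=V_i^0+\int_0^t(g_i+E_i)\,\dif s+\sqrt{2\sigma_N}\,W_i(t)+O(N^{-3/8}),\label{drag1}\\
\int_0^t(G_i-g_i-E_i)\,\dif s=O(N^{-3/8}).\label{drag2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\Psi_i=\Psi(\cdot-X_i)$. For $t<\tau_i$, define $E_i$ by
\[
\xi\cdot(g_i+E_i)=-N\int\nabla u:\nabla(\Psi_i\xi).
\]
Lemma \ref{lem:trace}, applied to the active particles, bounds $[u]_i-\bar u(X_i)$ as claimed. The rest of \eqref{Ei} follows from \eqref{st1}, \eqref{st2} and \eqref{Di}, since $N^{-1/4}\le\eta^{1/3}$.

Let $\gamma(X)$ be smooth, equal to $1$ if $\min_{j\ne i}|X_i-X_j|\ge3r/4$, and equal to $0$ if this minimum is at most $r/2$. Then $N\gamma\Psi_i\xi$ is a test field. While $i$ is active, it coincides with $N\Psi_i\xi$, and so does its time derivative. Insert it in \eqref{weak}. By \eqref{st3}, the fluid momentum $N\int u\cdot\Psi_i\xi$ is $O(N^{-3/8})$. The transport and convection terms together contribute at most $Cr\int_0^{\tau_i}D_i^2\le CN^{-1/2}$. This proves \eqref{drag1}.

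Since $d_i\le D_i$, \eqref{GHI} gives $\int_0^{\tau_i}|H_i|\le CN^{-3/4}$. Subtracting \eqref{drag1} from the integrated form of \eqref{P} gives \eqref{drag2}.
\end{proof}

\subsection{Comparison with independent particles}
The field $\bar u$ is still too rough for a direct passage to the limit. We now replace the scale $\eta$ by a fixed one. For $t\le\tau_i$ let
\[
U_i(t)=V_i^0+\int_0^t(g_i+E_i)\,\dif s+\sqrt{2\sigma_N}\,W_i(t),\qquad Y_i(t)=X_i^0+\int_0^tU_i\,\dif s .
\]
After $\tau_i$, continue by $\dot Y_i=U_i$ and $\dif U_i=(\bar u(Y_i)-U_i)\dif t+\sqrt{2\sigma_N}\,\dif W_i$. By \eqref{drag1},
\begin{align}\label{close}
|X_i-Y_i|+|V_i-U_i|\le CN^{-3/8}\qquad\text{for a.e. }t<\tau_i .
\end{align}

\begin{proposition}\label{prop:density}
Let $\varphi\in C^1_c([0,T]\times\T^3\times\R^3)$ take values in $[0,1]$, and let $s\in(0,1/4)$ and $\ell\ge1$. Then
\begin{gather}
\int_0^T\<\mu^N_t,\varphi_t\>\,\dif t\le C\|\varphi\|_{L^1}+o_\mP(1),\label{dens}\\
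\frac1N\sum_i\int_0^T1\wedge\big|g_i+V_i-\kappa_s*u(X_i)\big|\,\dif t\le C(\ell^3s+\ell^{-2})+o_\mP(1).\label{repl}
\end{gather}
\end{proposition}

\begin{proof}
The field $\bar u$ depends on all particles. We remove this dependence by a union bound over deterministic fields, in the spirit of \cite{Hol16}.

\emph{Step 1: a finite family of fields.} Apply \eqref{time} to the Leray projection of $\kappa_{\eta/2}(x-\cdot)\xi$, for a countable dense set of $x$. Its $C^1$ norm is at most $C\|\kappa_{\eta/2}\|_{H^3}\le C\eta^{-5}$. So on $\{\zeta=T\}$, and outside a null set of times, $\bar u$ varies by at most $C\eta$ on time intervals of length $\eta^{12}$.

A ball of radius $L$ in $W^{1,\infty}(\T^3)$ contains an $\eta$-net for the uniform norm with at most $\exp(C(L/\eta)^3)$ elements \cite{KT61}. Take $L=C\eta^{-5/2}$ and choose one element on each time interval. We obtain a deterministic set $\mathcal B$ of fields, Lipschitz in $x$ and piecewise constant in $t$, with
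\[
\log|\mathcal B|\le C\eta^{-23}=CN^{23/30}.
\]
The events $\Omega_\beta=\{\zeta=T,\ \|\bar u-\beta\|_{L^\infty_{t,x}}\le C\eta\}$, $\beta\in\mathcal B$, cover $\{\zeta=T\}$.

\emph{Step 2: change of measure.} For $\beta\in\mathcal B$, define $\Gamma^\beta$ by
\[
\dif U_i=\big(\beta(t,Y_i)-U_i+\Gamma_i^\beta\big)\dif t+\sqrt{2\sigma_N}\,\dif W_i .
\]
On $\Omega_\beta$, \eqref{close} gives $|\Gamma^\beta_i|\le\1_{\{t<\tau_i\}}|E_i|+C\eta^{-5/2}N^{-3/8}+C\eta$. By \eqref{Ei}, on this event $\int_0^T|\Gamma^\beta|^2<K:=CN\eta^{1/3}$. Stop $\Gamma^\beta$ when its squared integral reaches $K$, and let $\mQ_\beta,\widetilde W$ be given by Lemma \ref{lem:gir}. On $\Omega_\beta$, the pair $(Y_i,U_i)$ coincides with the solution of
\[
\dot Y=U,\qquad\dif U=(\beta(t,Y)-U)\,\dif t+\sqrt{2\sigma_N}\,\dif\widetilde W_i
\]
that starts from $(X_i^0,V_i^0)$.

Under $\mQ_\beta$, the joint law of these $N$ solutions is at most twice the law of independent copies started from $f_0$. For each noise path, the flow has Jacobian $\exp(-3t)$. So each copy has a density bounded by $\exp(3T)\|f_0\|_\infty$, whatever $\beta$ and $\sigma_N$ are.

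Let $\varphi^\beta(t,x,v)$, $\beta\in\mathcal B$, be deterministic measurable functions with values in $[0,1]$, and let $\delta>0$. Hoeffding's inequality and \eqref{transfer} give
\begin{align}\label{union}
\begin{split}
&\sum_{\beta\in\mathcal B}\mP\Big(\Omega_\beta,\ \frac1N\sum_i\int_0^T\varphi^\beta(t,Y_i,U_i)\,\dif t>C\|\varphi^\beta\|_{L^1}+\delta\Big)\\
&\qquad\le2\exp\Big(CN^{23/30}+\frac{CN^{89/90}}{\sigma_N}-\frac{N\delta^2}{T^2}\Big)\longrightarrow0 .
\end{split}
\end{align}

\emph{Step 3: conclusion.} The choice $\varphi^\beta=\varphi$, together with \eqref{few} and \eqref{close}, gives \eqref{dens}. For \eqref{repl}, take
\[
\varphi^\beta=\1_{\{|v|\le\ell+1\}}\,\big(1\wedge|\beta-\kappa_s*\beta|\big).
\]
On $\Omega_\beta$, \eqref{apriori} gives $\|\varphi^\beta\|_{L^1}\le C\ell^3(s+\eta)$. On the same event, uniformly over the particles with $\tau_i=T$ and for a.e.\ $t$,
\[
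g_i+V_i=\beta(Y_i)+o(1),\qquad\kappa_s*u(X_i)=\kappa_s*\beta(Y_i)+o(1).
\]
The other particles are negligible by \eqref{few}. By \eqref{apriori}, the fraction of particles with $|V_i|>\ell$ is at most $C\ell^{-2}$. So \eqref{union} gives \eqref{repl}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:limit}

\emph{Step 1: approximate equations.} Let $\varphi\in C_c^\infty(\T^3\times\R^3)$. Apply It\^o's formula to $\varphi(Y_i,U_i)$ stopped at $\tau_i$, and average over $i$. The martingale has bracket $O(1/N)$. By \eqref{few}, \eqref{Ei} and \eqref{close},
\begin{align}\label{approx1}
\begin{split}
\<\mu_t^N,\varphi\>={}&\<f_0,\varphi\>+\int_0^t\<\mu^N_s,v\cdot\nabla_x\varphi+\sigma\Delta_v\varphi\>\,\dif s\\
&+\frac1N\sum_i\int_0^tg_i\cdot\nabla_v\varphi(X_i,V_i)\,\dif s+o_\mP(1).
\end{split}
\end{align}
Here and below the errors are uniform in $t$ outside a null set.

Let $\psi$ be smooth and divergence free. If $\tau_i=T$, then \eqref{drag2} and an integration by parts in time give
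\[
\Big|\int_0^t(G_i-g_i-E_i)\cdot\psi(X_i)\,\dif s\Big|\le C\|\psi\|_{C^1}N^{-3/8}\Big(1+\int_0^T|V_i|\,\dif s\Big).
\]
The terms $G_i$ and $g_i$ with $\tau_i<T$ contribute $o_\mP(1)$ to the average over $i$. This follows from \eqref{few}, the Cauchy--Schwarz inequality and the $L^2$ bounds on $G$ and $g$. So \eqref{fluid} becomes
\begin{align}\label{approx2}
\begin{split}
\int(u^N(t)-u_0)\cdot\psi={}&\int_0^t\!\!\int(u^N\otimes u^N-\nabla u^N):\nabla\psi\,\dif x\,\dif s\\
&-\frac1N\sum_i\int_0^tg_i\cdot\psi(X_i)\,\dif s+o_\mP(1).
\end{split}
\end{align}

\emph{Step 2: compactness.} Realize the solutions for all $N$ on one product space. Take countable dense families of test functions, and rational $s,\ell$. Every subsequence has a further subsequence along which, almost surely, $\zeta=T$ eventually and all errors in \eqref{zeta}, \eqref{dens}, \eqref{repl}, \eqref{approx1} and \eqref{approx2} tend to zero. Fix such an outcome. It suffices to show that any further subsequence has a limit point in $\mathcal S$ for the distance in \eqref{main}. From here on the argument is deterministic.

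Apart from the errors, the right-hand sides of \eqref{approx1} and \eqref{approx2} are uniformly $\frac12$-H\"older in $t$. By \eqref{apriori}, the measures $\mu^N_t$ lie in a $\mathcal W_1$-compact set, and the fields $u^N(t)$ lie in a ball of $L^2$. The Arzel\`a--Ascoli theorem gives a subsequence along which $\mu^N_t\to\mu_t$ in $\mathcal W_1$ and $u^N(t)\to u(t)$ weakly in $L^2$. Both convergences are uniform outside a null set of times, and the limits are continuous in these topologies, with initial values $f_0$ and $u_0$.

The bound in $L^2(0,T;H^1)$ then gives $u^N\to u$ strongly in $L^2_{t,x}$ and $\nabla u^N\to\nabla u$ weakly. By \eqref{dens} and continuity in time, $\mu_t$ has a density $f_t\le C$.

\emph{Step 3: identification of the drag.} Consider the measures
\[
\Lambda^N=\frac1N\sum_i\delta_{(X_i,V_i,g_i)}(\dif x,\dif v,\dif g)\,\dif t .
\]
Their second moments are bounded, by \eqref{apriori} and \eqref{Ei}. Along a subsequence they converge weakly to some $\Lambda$, whose $(t,x,v)$-marginal is $f$. The function $\kappa_s*u$ is continuous in $(t,x)$, and $\kappa_s*u^N\to\kappa_s*u$ in $L^2(0,T;L^\infty)$. So \eqref{repl} yields
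\[
\int1\wedge|g+v-\kappa_s*u(t,x)|\,\dif\Lambda\le C(\ell^3s+\ell^{-2}).
\]
Let $s\to0$. Then $\kappa_s*u\to u$ Lebesgue-a.e., hence $\Lambda$-a.e. Letting $\ell\to\infty$ afterwards, we find
\[
g=u(t,x)-v\qquad\Lambda\text{-a.e.}
\]
The drag terms in \eqref{approx1} and \eqref{approx2} are linear in $g$, hence uniformly integrable. We can pass to the limit, and $(f,u)$ solves \eqref{VNS}.

\emph{Step 4: the energy inequality.} Let $O^N_t$ be the union of the balls $B(X_i,r/4)$ over the active particles. These balls are disjoint, so \eqref{st2} and \eqref{Ei} give
\[
\int_0^t\|\nabla u^N\|_2^2\,\dif s\ge\int_0^t\!\!\int_{\T^3\setminus O^N_s}|\nabla u^N|^2\,\dif x\,\dif s+\frac1N\sum_i\int_0^t|g_i|^2\,\dif s-o(1).
\]
Since $|O^N_s|\le Nr^3\to0$, the fields $\1_{\T^3\setminus O^N}\nabla u^N$ still converge weakly to $\nabla u$. By lower semicontinuity and Step 3,
\[
\liminf_N\int_0^t\|\nabla u^N\|_2^2\,\dif s\ge\int_0^t\Big(\|\nabla u\|_2^2+\iint|u-v|^2f\Big)\dif s .
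\]
For a.e.\ $t$ we also have $\liminf_N\frac12\|\bu^N(t)\|_\mH^2\ge\mathcal E(t)$. Now \eqref{energy} and \eqref{zeta} give \eqref{energy-limit}. Hence $(f,u)\in\mathcal S$, and the theorem is proved. \qed

\end{document}
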